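\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\proof}{\noindent{\sc Proof.} \quad}
\newcommand{\proofof}[1]{\noindent{\sc Proof} of #1. \quad}
\newcommand{\qed}{\hfill$\Box$ \vskip.2cm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\bom}{\overline{\Omega}}
\newcommand{\pO}{\partial\Omega}
\newcommand{\io}{\int_\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\delta}
\newcommand{\lam}{\lambda}
\newcommand{\sig}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\M}{\mathcal{M}_+}
\newcommand{\T}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}_m}
\newcommand{\dist}{{\rm dist}}
\newcommand{\oW}{\overline{W}}
\newcommand{\wh}{\widehat}
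\allowdisplaybreaks

\begin{document}
\title{Initial traces and dissolution of singular measures\\
in the Neumann problem for logarithmic\\ and super-fast diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The equation $u_t=\nabla\cdot(u^{m-1}\nabla u)$ with $m\le 0$ is studied under no-flux boundary conditions in smoothly bounded
domains of arbitrary dimension $n$. The measures occurring as initial traces of $L^1$-valued solutions are characterized,
and each such solution is shown to be determined by its trace.

When $m=0$, the singular part of the evolution from an arbitrary measure $\mu$ is computed. Inside the domain it equals
$(1-4\pi t/D_\mu)_+\,\mu$, where $D_\mu$ is the upper logarithmic average of the $(n-2)$-dimensional density ratios of $\mu$.
The same quantity decides the solvability of $-\Delta v+e^v-1=\mu$ and gives the formula $\min\{1,4\pi/D_\mu\}\,\mu$ for the
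associated reduced measure, which answers a question of Brezis, Marcus and Ponce.
When $m<0$, the initial traces are precisely the measures vanishing on a class of Carleson-type sets
of critical dimension $n-\frac{2}{1-m}$.
\end{abstract}

\section{Introduction}
One of the basic questions about the nonlinear diffusion equation
\begin{equation}\label{00}
  u_t=\nabla\cdot(u^{m-1}\nabla u)
\end{equation}
is which measures can be initial values of its nonnegative solutions, and whether these values determine the solutions.
For $m=1$ the answer goes back to Widder (\cite{Wid}). It is classical also for $m>1$ (\cite{AC}, \cite{BCP}, \cite{P82})
and for $\frac{(n-2)_+}{n}<m<1$ (see \cite{DK}); in all these cases there is no local restriction on the measure.
If $0<m\le\frac{n-2}{n}$, on the other hand, Dirac masses do not diffuse (\cite{BrF}), and Pierre found that a finite measure
is admissible if and only if it vanishes on the sets of zero $W^{2,\frac{1}{1-m}}$-capacity (\cite{P87}).

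For $m\le 0$ the exponent $\frac1{1-m}$ no longer exceeds $1$, and much less is known. The theory is well developed when $n=1$ and
$m>-1$ (\cite{ERV}), and when $n=2$ and $m=0$, where (\ref{00}) is the Ricci flow. In the latter case point masses decrease at rate
$4\pi$ (\cite{V07}), and nonatomic measures generate unique complete flows (\cite{TY}).
In general dimensions, measure-valued solutions have been constructed for Dirichlet problems with bounded or logarithmic
nonlinearities that are regular at $u=0$ (\cite{PST}, \cite{OPS}). These works show that singular parts do not increase, and that
for bounded nonlinearities mass on polar sets does not move. They also give sufficient conditions for solutions to be functions.
We are not aware, however, of a counterpart of Pierre's theorem for any $m\le 0$ when $n\ge 3$.

\medskip\noindent
{\bf The Neumann problem with measures as initial data.} \quad
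Apart from the low-dimensional cases just mentioned, the Cauchy problem for (\ref{00}) with $m\le0$ has no solutions of finite mass,
and the homogeneous Dirichlet problem is not solvable either (\cite{V92}, \cite{DdP}). A natural setting for our question therefore is
\begin{equation}\label{0}
  \left\{\begin{array}{ll}
  u_t=\nabla\cdot(u^{m-1}\nabla u), \qquad & x\in\Om,\ t>0,\\[1mm]
  \frac{\partial u}{\partial\nu}=0, & x\in\pO,\ t>0,
  \end{array}\right.
\end{equation}
where throughout the paper $\Om\subset\R^n$, $n\ge1$, is a bounded domain with smooth boundary.
Extending \cite{IPS}, Tao and Winkler recently showed that (\ref{0}) has a unique smooth positive solution for all nontrivial
nonnegative data in $L^s(\Om)$ with $s\ge1$ and $s>\frac{n(1-m)}{2}$ (\cite{TW}). Our aim is to determine the optimal class of data,
and to describe what happens beyond it.

We let $\M$ be the set of nonzero finite nonnegative Borel measures on $\bom$, write $\|\cdot\|$ for the total variation norm, and
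denote the Neumann heat semigroup by $(P_s)_{s>0}$. We put $\Psi(\xi):=\frac1m\xi^m$ if $m<0$ and $\Psi(\xi):=\ln\xi$ if $m=0$.
For $w\in L^1(\Om)$, the symbol $\Delta w$ stands for the functional $\vp\mapsto\io w\Delta\vp$ on
\[
  \T:=\Big\{\vp\in C^2(\bom)\ \Big|\ \tfrac{\partial\vp}{\partial\nu}=0 \mbox{ on }\pO\Big\},
\]
so that it incorporates the boundary condition. Every measure then has a well-defined evolution.

\begin{prop}\label{prop1}
Let $m\le0$ and $\mu\in\M$, and for $\eps>0$ let $u_\eps$ be the classical solution of (\ref{0}) with $u_\eps(\cdot,0)=P_\eps\mu$.
Then there exist $u\in C^0((0,\infty);L^1(\Om))$ and measures $\sig_t$, singular with respect to Lebesgue measure and satisfying
$0\le\sig_t\le\sig_s\le\mu$ for $0<s<t$, such that for each $t>0$, as $\eps\searrow0$,
\[
  u_\eps(\cdot,t)\to u(\cdot,t) \ \mbox{ in measure}
  \qquad\mbox{and}\qquad
  u_\eps(\cdot,t)\stackrel{\star}{\rightharpoonup}\mu_t:=u(\cdot,t)\,dx+\sig_t .
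\]
Moreover, one of the following alternatives holds:

{\rm i)} \ $u\equiv0$, and $\sig_t=\mu$ for all $t>0$.

{\rm ii)} \ For all $t>0$ we have ${\rm ess\,inf}_\Om\, u(\cdot,t)>0$, $\Psi(u)\in L^1(\Om\times(0,t))$ and
\begin{equation}\label{weak}
  \mu_t-\mu=\Delta\int_0^t\Psi(u(\cdot,s))\,ds .
\end{equation}
\end{prop}

The main task is to identify $\sig_t$.

\medskip\noindent
{\bf Logarithmic diffusion: An explicit law for the singular part.} \quad
With $\omega_n$ denoting the area of the unit sphere in $\R^n$, for $r\in[0,1)$ and $x\in\R^n$ we let
\begin{equation}\label{D}
  U_r\mu(x):=\frac1{\omega_n}\int_r^1\frac{\mu(B_s(x))}{s^{n-2}}\,\frac{ds}{s}
  \qquad\mbox{and}\qquad
  D_\mu(x):=\limsup_{r\searrow0}\frac{2\pi\, U_r\mu(x)}{\ln\frac1r}\in[0,\infty].
\end{equation}
For $n\ge2$ the unit ball in $\R^{n-2}$ has volume $\frac{\omega_n}{2\pi}$, so $D_\mu$ is the upper $(n-2)$-dimensional
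average density, or order-two density, introduced into fractal geometry by Bedford and Fisher (\cite{BF}).
We further set $\kappa:=1$ in $\Om$ and $\kappa:=2$ on $\pO$, and use the conventions $\frac10=\infty$ and $\frac1\infty=0$.

\begin{theo}\label{theo2}
Let $n\ge1$ and $m=0$. Then for every $\mu\in\M$,
\begin{equation}\label{law}
  \sig_t=\Big(1-\frac{4\pi t}{\kappa D_\mu}\Big)_+\,\mu
  \qquad\mbox{for all } t>0 .
\end{equation}
\end{theo}

If $n=2$, then $D_\mu(x)=\mu(\{x\})$, and we recover the rate found in \cite{V07}. If $\mu=a\,\HH^{n-2}|_\Sigma$ with a smooth
surface $\Sigma\subset\Om$ of codimension two, then $\sig_t=(a-4\pi t)_+\HH^{n-2}|_\Sigma$. For general measures the averaging in
(\ref{D}) matters: the evolution does not notice if the density ratios become moderately large along a sparse set of scales.

Our argument also settles a stationary question. A finite measure $\mu$ on $\Om$ is called {\em good} if
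\begin{equation}\label{ell}
  -\Delta v+e^v-1=\mu \quad\mbox{in }\Om, \qquad v=0\quad\mbox{on }\pO,
\end{equation}
has a solution. Here it is required that $v,e^v\in L^1(\Om)$, and the equation is tested with functions in $C^2(\bom)$ vanishing
on $\pO$. The largest good measure below $\mu$ is the {\em reduced measure} $\mu^\star$ of Brezis, Marcus and Ponce (\cite{BMP}).
In the plane, good measures are those without atoms of mass larger than $4\pi$ (\cite{V83}). For $n\ge3$ the condition
$\mu\le4\pi\HH^{n-2}$ is sufficient, with optimal constant (\cite{BLOP}), but it is not necessary (\cite{Pon}). Finding
$\mu^\star$ for $n\ge3$ was posed as a problem in \cite{BMP}, and as far as we know it has remained open.

\begin{theo}\label{theo3}
Let $n\ge2$, and let $\mu$ be a finite nonnegative measure on $\Om$. Then (\ref{ell}) has a solution if and only if
$D_\mu\le4\pi$ holds $\mu$-a.e. In general,
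\[
  \mu^\star=\min\Big\{1,\frac{4\pi}{D_\mu}\Big\}\,\mu .
\]
\end{theo}

\noindent
{\bf Super-fast diffusion: Carleson sets.} \quad
For $m<0$, the role of Pierre's null sets is taken by the following class.

\begin{defi}\label{defi4}
Let $m<0$. For compact $E\subset\bom$ we put
\[
  \CC(E):=\inf\bigg\{\|\Delta w\|+\io w^{\frac1m}\ \bigg|\ 0\le w\in C^0(\bom),\ w=0\mbox{ on }E,\
  \Delta w\mbox{ is a finite measure on }\bom\bigg\},
\]
and we call $E$ an {\em $m$-Carleson set} if $\CC(E)<\infty$.
\end{defi}

\begin{theo}\label{theo5}
Let $n\ge1$, $m<0$ and $\mu\in\M$. Then $\sig_t=0$ for all $t>0$ if and only if $\mu(E)=0$ for every $m$-Carleson set $E$.
Moreover, there exists $C=C(m)>0$ such that for each such set,
\begin{equation}\label{5.1}
  \sig_t(E)\ge\mu(E)-C\,\CC(E)\,t^{\frac1{1-m}} \qquad\mbox{for all }t>0,
\end{equation}
and $\sig_t\to\mu|_{\{U_0\mu=\infty\}}$ in total variation as $t\to\infty$.
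\end{theo}

The critical dimension for these sets can be identified, and if $n=1$ they have a complete metric description.

\begin{prop}\label{prop6}
Let $m<0$ and $d:=n-\frac2{1-m}$, and let $E\subset\bom$ be compact and nonempty.

{\rm i)} \ If $\io\dist(x,E)^{-\frac2{1-m}}dx<\infty$, then $E$ is an $m$-Carleson set. If $n=1$, the converse also holds.

{\rm ii)} \ If $E$ is an $m$-Carleson set, then $d>0$ and $\HH^d(E)=0$.
\end{prop}

For $n=1$ and $m<-1$ we thus obtain the null sets whose complementary intervals satisfy $\sum_j|I_j|^d<\infty$. These are power-type
versions of the sets from \cite{Car}, which explains the name; they also occur in the semilinear boundary problem studied in \cite{IN}.
For subsets of $\Om$, part ii) is essentially known from \cite{DPP}.

\medskip\noindent
{\bf Classification of solutions.} \quad
By the $L^1$-contraction property (\cite[Lemma 4.1]{TW}), the solution operator of (\ref{0}) for smooth positive data extends uniquely
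to a semigroup $(S(t))_{t\ge0}$ of contractions on the nonnegative cone of $L^1(\Om)$.

\begin{defi}\label{defi7}
A {\em mild solution} of (\ref{0}) is a family $(u(\cdot,t))_{t>0}$ of nontrivial nonnegative functions in $L^1(\Om)$ such that
$u(\cdot,s+t)=S(t)u(\cdot,s)$ for all $s>0$ and $t>0$.
\end{defi}

Nothing is assumed here about $t\searrow0$. In particular, every positive classical solution in $\bom\times(0,\infty)$ is mild.
The question raised at the beginning now has the following answer.

\begin{theo}\label{theo8}
Let $n\ge1$ and $m\le0$. For each mild solution $u$ of (\ref{0}) there is $\mu\in\M$ such that
$u(\cdot,t)\stackrel{\star}{\rightharpoonup}\mu$ as $t\searrow0$. The map $u\mapsto\mu$ is a bijection from the set of
mild solutions onto
\[
  \begin{array}{ll}
  \big\{\mu\in\M\ \big|\ D_\mu=0\ \ \mu\mbox{-a.e.}\big\} & \mbox{if } m=0,\\[2mm]
  \big\{\mu\in\M\ \big|\ \mu(E)=0\mbox{ for every $m$-Carleson set }E\big\}\qquad & \mbox{if } m<0,
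  \end{array}
\]
and its inverse is given by Proposition \ref{prop1}.
\end{theo}

\noindent{\bf Remark.} \quad
i) \ Theorems \ref{theo2} and \ref{theo5} show exactly how far the immediate onset of positivity discovered in \cite{TW} extends.
It occurs for every $\mu\in\M$, except when $m=0$ and $D_\mu=\infty$ $\mu$-a.e., or $m<0$ and $U_0\mu=\infty$ $\mu$-a.e.
In these two cases nothing moves at all.

ii) \ Let $m<0$. If $d\le 0$, every $\mu\in\M$ is an initial trace. If $d>0$, measures vanishing on $\HH^d$-null sets are
initial traces, while measures charging a set of packing dimension less than $d$ are not. For $n\ge2$ we do not
have a purely metric description of the $m$-Carleson sets between these bounds.

iii) \ Mild solutions need not be bounded; see \cite[Proposition 1.7]{TW}.

\section{Time-integrated solutions. Proof of Proposition \ref{prop1}}
We write $q:=\frac1{1-m}\in(0,1]$, $\Phi:=-\Psi$ and $\beta:=\Phi^{-1}$. Both $\Phi$ and $\beta$ are convex and decreasing, and we have
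$\Phi(\xi)\ge-\xi$ and $\beta(\xi)\to0$ as $\xi\to\infty$. We often abbreviate $u(\cdot,t)$ by $u(t)$, and $c$ and $C$ denote positive constants
that may change from line to line.

Let $g(\rho):=\frac1{\omega_n}\int_{\min\{\rho,1\}}^1s^{1-n}ds$. Then $x\mapsto g(|x|)$ is the positive part of a fundamental
solution of $-\Delta$, and
\begin{equation}\label{Ug}
  U_r\mu(x)=\int g\big(\max\{|x-y|,r\}\big)\,d\mu(y).
\end{equation}
With $p_s$ denoting the kernel of $P_s$, we introduce the symmetric Neumann function
\[
  G(x,y):=c_0+\int_0^\infty\Big(p_s(x,y)-\frac1{|\Om|}\Big)ds
\]
and put $G\mu:=\int G(\cdot,y)d\mu(y)$. Away from $x$, the function $G(x,\cdot)$ is smooth, has Laplacian $\frac1{|\Om|}$ and satisfies the
Neumann condition. For $\mu\in\M$ we have $GP_s\mu=P_sG\mu\to G\mu$ at every point as $s\searrow0$. If $\Delta w$ is a finite measure, then
\begin{equation}\label{rep}
  w=\frac1{|\Om|}\io w-G\Delta w \qquad\mbox{a.e.~in }\Om .
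\end{equation}
We fix $c_0$ according to the following standard estimates, whose derivation is recalled in the appendix.

\begin{lem}\label{lemG}
If $c_0$ is large enough, then for all $x\ne y$ in $\bom$,
\begin{equation}\label{G1}
  c\,\big(1+g(|x-y|)\big)\le G(x,y)\le C\big(1+g(|x-y|)\big)
  \qquad\mbox{and}\qquad |\nabla_yG(x,y)|\le C|x-y|^{1-n}.
\end{equation}
For each compact $K\subset\Om$ there is $C(K)>0$ such that
\begin{equation}\label{G2}
  \big|G(x,y)-\kappa(x)g(|x-y|)\big|\le C(K)\big(1+|x-y|^{\frac52-n}\big)
  \qquad\mbox{for $x\in K\cup\pO$ and }y\in\bom\setminus\{x\}.
\end{equation}
\end{lem}

The following consequence of Kato's inequality will be used for positivity, for continuity and for uniqueness.

\begin{lem}\label{lemK}
Let $w\in L^1(\Om)$ and $0\le z\in L^1(\Om)$ satisfy $\Delta w\ge-z$, and let $\del>0$ and $b>0$ be such that $z\le b$ a.e.~in $\{w>\del\}$.
Then $s\mapsto P_s(w-\del)_++bs$ is nondecreasing, and
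\[
  w\le\del+b+C(\Om)\|w\|_{L^1(\Om)}\qquad\mbox{a.e.~in }\Om.
\]
\end{lem}
\proof
Let $H\in C^2(\R)$ be convex with $0\le H'\le1$ and $H=0$ on $(-\infty,\del]$. Then $\Delta H(P_sw)\ge-H'(P_sw)P_sz$, and
letting $s\searrow0$ gives $\Delta H(w)\ge-H'(w)z\ge-b$. Approximating $(\cdot-\del)_+$ by such $H$, we find
$\Delta(w-\del)_+\ge-b$ and hence $\partial_sP_s(w-\del)_+\ge-b$. In particular, $(w-\del)_+\le P_1(w-\del)_++b$ a.e.
\qed

The solutions $u_\eps\in C^{2,1}(\bom\times[0,\infty))$ are positive and have mass $\|\mu\|$. For $\lam>1$, the function
$\lam^{-q}u_\eps(x,\lam t)$ solves (\ref{0}) with smaller initial data. As in \cite{BC}, comparison thus shows that
\begin{equation}\label{AB}
  t\mapsto t^{-q}u_\eps(x,t)\quad\mbox{is nonincreasing.}
\end{equation}
We will mainly work with
\[
  W_\eps(x,t):=\int_0^t\Phi(u_\eps(x,s))\,ds \qquad\mbox{and}\qquad a_\eps(t):=\frac1{|\Om|}\io W_\eps(\cdot,t).
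\]
From (\ref{0}), (\ref{rep}) and Jensen's inequality we obtain
\begin{equation}\label{W}
  \Delta W_\eps(t)=P_\eps\mu-u_\eps(t),\qquad
  W_\eps(t)=a_\eps(t)+Gu_\eps(t)-P_\eps G\mu,\qquad
  a_\eps(t)\ge t\,\Phi\Big(\frac{\|\mu\|}{|\Om|}\Big).
\end{equation}
Since $u_\eps(s)\ge(s/t)^qu_\eps(t)$ for $s<t$, we have $W_\eps(t)\le\frac tq\Phi(u_\eps(t))$ if $m<0$, and
$W_\eps(t)\le t\,\Phi(u_\eps(t))+t$ if $m=0$. In both cases,
\begin{equation}\label{up}
  u_\eps(t)\le e\,\beta\Big(\frac{qW_\eps(t)}{t}\Big)\qquad\mbox{for all }t>0.
\end{equation}
Comparison of potentials is a familiar tool for measure data (\cite{P82}). Here it can be applied to very rough functions, because
by convexity the smoothing operator $P_\eps$ preserves supersolutions. An elliptic version of this observation appears in \cite{BMP}.

\begin{lem}\label{lemC}
Let $0\le\oW_0\in L^1(\Om)$, and let $z>0$ be such that $z$ and $\Phi(z)$ lie in $L^1(\Om\times(0,T))$ for all $T>0$.
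If $\oW(t):=\oW_0+\int_0^t\Phi(z(s))ds$ satisfies $\Delta\oW(t)+z(t)\le\mu$ for a.e.~$t>0$, then
\[
  W_\eps(t)\le P_\eps\oW(t)\qquad\mbox{for all $\eps>0$ and }t>0.
\]
\end{lem}
\proof
The function $Y:=W_\eps-P_\eps\oW$ takes values in $\T$. As a map into $C^0(\bom)$ it is locally absolutely continuous and
a.e.~differentiable. Therefore $M(t):=\max_{\bom}Y(t)$ is locally absolutely continuous, and for a.e.~$t$ we have $M'(t)=Y_t(x,t)$ at any
maximum point $x$ of $Y(t)$. At such a point $\nabla Y=0$ and $\Delta Y\le0$; thanks to the Neumann condition this is true also if $x\in\pO$.
Since $\Delta Y\ge P_\eps z-u_\eps$, we infer that $u_\eps\ge P_\eps z$ at $(x,t)$, and so
\[
  Y_t(x,t)\le\Phi(P_\eps z)(x,t)-P_\eps\Phi(z)(x,t)\le0
\]
by Jensen's inequality. As $M(0)\le0$, the claim follows.
\qed

This yields convergence of the whole family of approximations.

\begin{lem}\label{lemL}
For each $t>0$, $a_\eps(t)$ increases to some $a(t)\le\infty$ as $\eps\searrow0$.

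{\rm i)} \ If $a(t_0)=\infty$ for some $t_0>0$, then $u_\eps(t)\to0$ in measure for all $t>0$.

{\rm ii)} \ Otherwise there is $u\in C^0((0,\infty);L^1(\Om))$ such that for all $t>0$ we have $\Phi(u)\in L^1(\Om\times(0,t))$,
$u_\eps(t)\to u(t)$ in measure, and $W_\eps(t)\to W(t):=\int_0^t\Phi(u(s))ds$ in $L^1(\Om)$.
\end{lem}
\proof
Lemma \ref{lemC}, applied with datum $P_\eps\mu$ and $\oW=W_\eps$, shows that
\begin{equation}\label{mon}
  W_\eta(t)\le P_{\eta-\eps}W_\eps(t)\qquad\mbox{for }0<\eps<\eta,
\end{equation}
which implies the monotonicity of $a_\eps(t)$. By (\ref{W}) and (\ref{G1}), $W_\eps(t)-a_\eps(t)$ is bounded in $W^{1,1}(\Om)$.

i) \ In this case $W_\eps(t_0)\to\infty$ in measure, so that $u_\eps(t_0)\to0$ in measure by (\ref{up}). This extends to $t>t_0$ by (\ref{AB}).
It extends to $t<t_0$ because $\io\min\{u_\eps,1\}=\|\mu\|-\io(u_\eps-1)_+$ is nondecreasing in time.

ii) \ Now $(W_\eps(t))_{\eps\in(0,1)}$ is relatively compact in $L^1(\Om)$. If $W'$ and $W''$ are limit points as $\eps\searrow 0$, then (\ref{mon}) gives
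$W_\eta(t)\le P_\eta W'$ for all $\eta>0$, and hence $W''\le W'$. By symmetry, $W_\eps(t)$ has a limit $W(t)$.

By (\ref{AB}), $W_\eps(x,t)$ is a convex function of $t^q$ if $m<0$, and $W_\eps(x,t)+t\ln t$ is convex in $t$ if $m=0$.
Any sequence $\eps\searrow0$ has a subsequence along which, for a.e.~$x$, $W_\eps(x,t)$ converges for all rational $t>0$.
By convexity the limit is locally Lipschitz in $t>0$, and $\Phi(u_\eps)=\partial_tW_\eps\to W_t$ a.e. Thus $u_\eps$ converges a.e.~to some
$u>0$, which is finite by Fatou's lemma and satisfies $\Phi(u)=W_t$. Mass conservation and (\ref{AB}) imply
\[
  \|u_\eps(t)-u_\eps(s)\|_{L^1(\Om)}\le2\big((t/s)^q-1\big)\|\mu\|\qquad\mbox{for }0<s<t .
\]
Hence $u$ has a representative in $C^0((0,\infty);L^1(\Om))$, and $u_\eps(t)\to u(t)$ in measure for every $t>0$. As $u$ is determined by $W$,
no subsequence is needed.

Finally, for $t<1$ convexity gives $W_\eps(t)\le t^qW_\eps(1)+t\ln\frac1t$, while $\io(W_\eps(t))_-\le t\|\mu\|$. Therefore $W(t)\to0$ in
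$L^1(\Om)$ as $t\searrow0$. Since $\Phi(u)+u\ge0$, monotone convergence shows that $\Phi(u)$ is integrable up to $t=0$ and that
$W(t)=\int_0^t\Phi(u)$.
\qed

It remains to locate the mass which is lost in the pointwise limit.

\medskip
\proofof{Proposition \ref{prop1}}
We take $u$ from Lemma \ref{lemL}, with $u:=0$ in case i). For $k>0$ and $0\le\vp\in\T$, testing (\ref{0}) shows that
\begin{equation}\label{k}
  \frac{d}{dt}\io(u_\eps-k)_+\vp\le\io\big(\Psi(u_\eps)-\Psi(k)\big)_+|\Delta\vp|\le k^{m-1}\|\mu\|\,\|\Delta\vp\|_{L^\infty(\Om)}.
\end{equation}
If $\mu=f\,dx+\mu^{\rm s}$ is the Lebesgue decomposition of $\mu$, then $(P_\eps\mu-k)_+\le P_\eps(\mu^{\rm s}+(f-k)_+)$.
Let $\mu_t$ be any weak-$\star$ limit point of $u_\eps(t)$. Along the corresponding sequence, $(u_\eps(t)-k)_+$ converges to
$\mu_t-\min\{u(t),k\}dx$. Integrating (\ref{k}) over $(0,t)$ and letting first $\eps\searrow0$ and then $k\to\infty$, we find that
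\[
  0\le\sig_t:=\mu_t-u(t)\,dx\le\mu^{\rm s}.
\]
In case i) this forces $\mu_t=\sig_t=\mu$, because $\|\mu_t\|=\|\mu\|$.

In case ii), (\ref{W}) identifies $\mu_t$ as $\mu-\Delta W(t)$, which is (\ref{weak}). Integrating (\ref{k}) over $(s,t)$ gives $\sig_t\le\sig_s$.
To see positivity, let $w:=W(2t)-W(t)$. Then $\Delta w=\mu_t-\mu_{2t}\ge-u(2t)$, and by (\ref{AB}),
\[
  t\,\Phi(2u(t))\le w\le t\,\Phi\big(\tfrac12u(2t)\big).
\]
The second inequality shows that $u(2t)$ is bounded on $\{w>1\}$, so $w$ is bounded from above by Lemma \ref{lemK}.
The first then gives a positive lower bound for $u(t)$.
\qed

Order and $L^1$-contraction are inherited by the measures $\mu_t$, and hence by their singular parts. If $\sig_t'$ belongs to the datum
$\mu'$, with $\sig'_t:=0$ for $\mu'=0$, we thus have
\begin{equation}\label{contr}
  \sig_t'\le\sig_t\quad\mbox{and}\quad\|\sig_t-\sig_t'\|\le\|\mu-\mu'\|\qquad\mbox{whenever }0\le\mu'\le\mu .
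\end{equation}

\section{Average densities. Proofs of Theorems \ref{theo2} and \ref{theo3}}
Let $\mu\ge0$ be a finite measure, let $\lam$ be a finite signed measure, and let $h=\frac{d\lam}{d\mu}$ be the density of the
$\mu$-absolutely continuous part of $\lam$. By the Besicovitch differentiation theorem (\cite[Chapter 2]{Mat}), for $\mu$-a.e.~$x$
we have $|\lam-h(x)\mu|(B_s(x))=o(\mu(B_s(x)))$ as $s\searrow0$. For such $x$ and every $\del>0$,
\begin{equation}\label{diff}
  U_r|\lam-h(x)\mu|(x)\le\del\,U_r\mu(x)+C(x,\del)\qquad\mbox{for all }r\in(0,1).
\end{equation}
In particular, for bounded Borel functions $h\ge0$,
\begin{equation}\label{hom}
  D_{h\mu}=h\,D_\mu\qquad\mu\mbox{-a.e.~in }\{h>0\}.
\end{equation}
We also note that $\{D_\mu>0\}\subset\{U_0\mu=\infty\}$ is a Lebesgue null set, which is empty if $n=1$.

Both theorems rest on the fact that $D_\mu$ measures the exponential integrability of potentials exactly.
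One direction comes from Jensen's inequality.

\begin{lem}\label{lemN}
Let $t>0$, and let $V\in L^1(\Om)$ be such that $e^{V/t}\in L^1(\Om)$ and $\lam:=-\Delta V$ is a finite measure on $\bom$.
If $\mu\in\M$ and $h:=\frac{d\lam}{d\mu}$, then
\[
  h\,\kappa\,D_\mu\le4\pi t\qquad\mu\mbox{-a.e.~in }\{h>0\}.
\]
\end{lem}
\proof
We may assume that $n\ge2$. Fix $x$ such that $h(x)>0$, that (\ref{diff}) holds, and that $\int_{B_s(x)\cap\Om}e^{V/t}\le C\mu(B_s(x))$ for
all small $s$. The last two properties hold $\mu$-a.e. We write $\kappa=\kappa(x)$, $G_x=G(x,\cdot)$ and $U_r=U_r\mu(x)$.
The constants below may depend on $x$, but not on $r$.

For small $r>0$ take a smooth concave function $H$ with $H(\xi)=\xi$ for $\xi\le\kappa g(r)$, with $H$ constant for
$\xi\ge\kappa g(r)+r^{2-n}$, and with $|H''|\le2r^{n-2}$. Then $\vp:=H(G_x)$ belongs to $\T$, and
\[
  -\Delta\vp=\zeta-\frac{H'(G_x)}{|\Om|},\qquad\mbox{where}\quad\zeta:=-H''(G_x)|\nabla G_x|^2\ge0 .
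\]
Integration shows that $b:=\io\zeta\in(0,1]$. By (\ref{G1}) if $n\ge3$, and by (\ref{G2}) if $n=2$, the function $\zeta$ is supported in
$\{r/c_1\le|y-x|<c_1r\}$ with some $c_1>1$. The gradient bound in (\ref{G1}) then gives $\zeta\le Cr^{-n}$, and hence
\[
  \io e^{V/t}\zeta\le Cr^{-n}\mu(B_{c_1r}(x))\le Cr^{-2}U_r .
\]
Jensen's inequality therefore yields
\begin{equation}\label{N1}
  \int\vp\,d\lam\le\io V\zeta+C\le bt\,\ln\Big(\frac1b\io e^{V/t}\zeta\Big)+C\le2t\ln\frac1r+t\ln(1+U_r)+C .
\end{equation}
On the other hand, for each $\del\in(0,1)$ Lemma \ref{lemG} implies that
\[
  (\kappa-\del)\,g\big(\max\{|x-y|,r\}\big)-C(\del)\le\vp(y)\le C\,g\big(\max\{|x-y|,r\}\big)+C .
\]
As $\vp\ge0$, we obtain from (\ref{Ug}) and (\ref{diff}) that
\[
  \int\vp\,d\lam\ge h(x)\int\vp\,d\mu-\int\vp\,d|\lam-h(x)\mu|\ge\big(h(x)\kappa-C\del\big)U_r-C(\del).
\]
We combine this with (\ref{N1}) and use $t\ln(1+U_r)\le\del U_r+C(\del)$. Dividing by $\ln\frac1r$ and letting $r\searrow0$ and then
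$\del\searrow0$ completes the proof.
\qed

The converse is the core of the argument. The hypothesis controls $U_r\mu$ only at points carrying $\mu$, and this control must be
transferred to all of $\R^n$ without loss in the leading constant. The difficulty is that a single scale may contribute a fixed
proportion of $\ln\frac1r$ to $U_r\mu$. We therefore select scales at which this happens only on a small set, and apply the maximum
principle at those scales alone.

\begin{lem}\label{lemE}
Let $\mu\ge0$ be a finite measure on $\R^n$ with compact support, and let $0<\theta<t$ be such that $D_\mu\le4\pi\theta$ holds $\mu$-a.e.
Then for each $\eta>0$ there is a compact set $E$ such that $\mu(\R^n\setminus E)<\eta$ and
\[
  \exp\Big(\frac1t\,U_0(\mu|_E)\Big)\in L^1_{loc}(\R^n).
\]
\end{lem}
\proof
We may assume that $\eta<\|\mu\|$. Fix $\del>0$ with $(1+\del)^4\theta<t$, and let $L_j:=(1+\del)^j$. By Egorov's theorem there are $r_0\in(0,1)$
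and a compact set $F$ with $\mu(\R^n\setminus F)<\frac\eta2$ such that
\begin{equation}\label{E1}
  U_r\mu(x)\le2(1+\del)\theta\ln\frac1r\qquad\mbox{for all $x\in F$ and }r\in(0,r_0).
\end{equation}
For large $j$ this entails
\[
  \int_{e^{-L_{j+1}}}^{e^{-L_j}}\bigg\{\int_F\frac{\mu(B_s(x))}{s^{n-2}}\,d\mu(x)\bigg\}\frac{ds}s\le CL_j .
\]
The interval of integration has measure $\del L_j$ with respect to $\frac{ds}s$. We can thus pick $\rho_j\in[e^{-L_{j+1}},e^{-L_j}]$ such that
$\int_F\rho_j^{2-n}\mu(B_{\rho_j}(x))\,d\mu(x)\le C$, with $C$ independent of $j$. The set of all $x\in F$ with
$\mu(B_{\rho_j}(x))>j^2\rho_j^{n-2}$ then has $\mu$-measure at most $Cj^{-2}$. By summability, there are $j_0\ge3$ and a compact set $E\subset F$ such that
$\mu(\R^n\setminus E)<\eta$ and
\begin{equation}\label{E2}
  \mu(B_{\rho_j}(x))\le j^2\rho_j^{n-2}\qquad\mbox{for all $x\in E$ and }j\ge j_0 .
\end{equation}
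Let $r_j:=\rho_j/j$, and suppose that $x\in E$ and $|y-x|\le r_j$. Since $B_s(y)\subset B_{s+r_j}(x)$, splitting the integral in (\ref{D}) at
$s=\rho_j-r_j$ and using (\ref{E2}) gives
\begin{align*}
  U_{r_j}\mu(y)&\le\frac1{\omega_n}\,\mu(B_{\rho_j}(x))\,\rho_j\,r_j^{1-n}
  +\frac1{\omega_n}\int_{\rho_j}^{1+r_j}\frac{\mu(B_s(x))}{(s-r_j)^{n-1}}\,ds\\
  &\le Cj^{n+1}+\Big(1-\frac1j\Big)^{1-n}\,U_{\rho_j}\mu(x).
\end{align*}
Here $U_{\rho_j}\mu(x)\le2(1+\del)^2\theta L_j$ by (\ref{E1}), and $j^{n+1}=o(L_j)$. For all large $j$, therefore,
\begin{equation}\label{E3}
  U_{r_j}(\mu|_E)\le\ell_j:=2(1+\del)^3\theta L_j
\end{equation}
holds in $\{\dist(\cdot,E)\le r_j\}$. By (\ref{Ug}), the function $U_{r_j}(\mu|_E)$ is continuous, has compact support, and is subharmonic
outside this set. The maximum principle thus extends (\ref{E3}) to all of $\R^n$.

By Fubini's theorem, the nonnegative function $U_0(\mu|_E)-U_{r}(\mu|_E)$ has integral $\frac{r^2}{2n}\mu(E)$ over $\R^n$. Hence
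\[
  \big|\{U_0(\mu|_E)>\ell_j+1\}\big|\le Cr_j^2\le Ce^{-2L_j}\qquad\mbox{for all large }j .
\]
The claim follows because
\[
  \sum_j e^{\ell_{j+1}/t}e^{-2L_j}=\sum_j\exp\Big\{-2\Big(1-\frac{(1+\del)^4\theta}{t}\Big)L_j\Big\}<\infty
\]
by our choice of $\del$.
\qed

Lemma \ref{lemN} bounds $\sig_t$ from below, and Lemma \ref{lemE} gives the matching upper bound for its total mass.

\medskip
\proofof{Theorem \ref{theo2}}
Fix $t>0$, and let $\wh\sig_t$ denote the right-hand side of (\ref{law}). We first show that $\sig_t\ge\wh\sig_t$. This is obvious in
case i) of Proposition \ref{prop1}. In case ii), the function $V:=\int_0^t\ln u(s)\,ds$ satisfies $-\Delta V=\mu-\sig_t-u(t)dx$, and
$e^{V/t}\le\frac1t\int_0^tu(s)ds\in L^1(\Om)$. On the Lebesgue null set $\{D_\mu>0\}$, the density of $-\Delta V$ with respect to $\mu$ is
$1-\frac{d\sig_t}{d\mu}$. Lemma \ref{lemN} thus gives $1-\frac{d\sig_t}{d\mu}\le\frac{4\pi t}{\kappa D_\mu}$ $\mu$-a.e.~on this set, as desired.

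It remains to prove that $\|\sig_t\|\le\|\wh\sig_t\|$. Let $0<\theta<t'<t$ and $\eta>0$, and put
\[
  \mu^\theta:=\min\Big\{1,\frac{4\pi\theta}{\kappa D_\mu}\Big\}\,\mu .
\]
By (\ref{hom}), Lemma \ref{lemE} applies to $\kappa\mu^\theta$. It provides a compact set $E\subset\bom$ such that $\mu':=\mu^\theta|_E$ satisfies
$\|\mu^\theta-\mu'\|<\eta$ and $\exp(U_0(\kappa\mu')/t')\in L^1(\Om)$. Shrinking $E$ slightly, we may assume that $E\cap\Om$ is compact.
Then (\ref{G2}) and the symmetry of $G$ give $G\mu'\le\frac t{t'}U_0(\kappa\mu')+C$, so that $e^{G\mu'/t}\in L^1(\Om)$.

If $\mu'\ne0$, then by (\ref{up}), (\ref{W}) and Jensen's inequality, the approximations $u_\eps'$ belonging to $\mu'$ satisfy
\[
  u_\eps'(t)\le C\exp\Big(\frac1tP_\eps G\mu'\Big)\le C\,P_\eps\big(e^{G\mu'/t}\big)
\]
with $C$ independent of $\eps$. They are therefore uniformly integrable, and $\sig_t'=0$. In any case, (\ref{contr}) yields
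\[
  \|\sig_t\|\le\|\mu-\mu'\|\le\int\Big(1-\frac{4\pi\theta}{\kappa D_\mu}\Big)_+d\mu+\eta .
\]
We conclude by letting $\eta\searrow0$ and $\theta\nearrow t$.
\qed

For the stationary problem we need two standard facts (see \cite{BMP}). First, solutions of (\ref{ell}) belong to $W_0^{1,1}(\Om)$ and satisfy
\[
  \|v_1-v_2\|_{L^1(\Om)}+\|e^{v_1}-e^{v_2}\|_{L^1(\Om)}\le C\|\mu_1-\mu_2\|,
\]
so the set of good measures is closed in total variation. Second, $\mu\ge0$ is good if $e^{U_0\mu}\in L^1(\Om)$. Indeed, the solutions of the
problems with truncated nonlinearity lie between $0$ and the Dirichlet potential of $\mu$, which is at most $U_0\mu+C$, and so dominated
convergence applies.

\medskip
\proofof{Theorem \ref{theo3}}
We may assume that $\mu\ne0$. If $D_\mu\le4\pi$ holds $\mu$-a.e.~and $\theta\in(0,1)$, then Lemma \ref{lemE} with $t=1$ shows that $\theta\mu$ is a limit of good measures.
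Hence $\mu$ is good.

Conversely, let $v$ solve (\ref{ell}), and let $\chi\in C_0^\infty(\Om)$ with $0\le\chi\le1$. Then $V:=\chi v$ satisfies $e^V\le1+e^v$, and
$-\Delta V-\chi\mu\in L^1(\Om)$. The density of $-\Delta V$ with respect to $\mu$ thus equals $\chi$ on $\{D_\mu>0\}$.
By Lemma \ref{lemN}, $D_\mu\le4\pi$ holds $\mu$-a.e.~in $\{\chi=1\}$, and hence in $\Om$.

Finally, $\mu^\star\ge0$ because the zero measure is good. By the above and (\ref{hom}), a measure $h\mu$ with $0\le h\le1$ is good if and only if
$h\le4\pi/D_\mu$ holds $\mu$-a.e. This gives the formula for $\mu^\star$.
\qed

\section{Carleson sets. Proofs of Theorem \ref{theo5} and Proposition \ref{prop6}}
Throughout this section $m<0$, so that $W_\eps\ge0$, $\beta(\xi)=(|m|\xi)^{1/m}$ and $\frac{q-1}m=q$.
We first estimate how much mass can leave a Carleson set.

\begin{lem}\label{lemB}
There is $C=C(m)>0$ such that (\ref{5.1}) holds for all $\mu\in\M$ and all $m$-Carleson sets $E$.
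\end{lem}
\proof
By (\ref{contr}) we may assume that $\mu$ is carried by $E$, and then $\sig_t(E)=\mu(E)-\io u(t)$. Let $w$ be as in Definition \ref{defi4}
with $\io w^{1/m}<\infty$. For fixed $t>0$ and $\del>0$, put $w_\eps:=t^qP_\eps w$ and
\[
  A_\eps:=\{w_\eps-\del-W_\eps(t)>0\}.
\]
Every $Y\in\T$ satisfies $\int_{\{Y>0\}}\Delta Y\le0$. Since $A_\eps\subset\{w_\eps>\del\}$, we thus obtain from (\ref{W}) that
\[
  \int_{A_\eps}u_\eps(t)\le t^q\|\Delta w\|+\int_{A_\eps}P_\eps\mu\le t^q\|\Delta w\|+\frac{t^q}\del\int P_{2\eps}w\,d\mu .
\]
The last integral tends to $\int w\,d\mu=0$ as $\eps\searrow0$. In $\{w_\eps>2\del\}\setminus A_\eps$ we have $W_\eps(t)\ge\frac12w_\eps$, so that
by (\ref{up}) and Jensen's inequality,
\[
  u_\eps(t)\le C(m)\big(t^{q-1}P_\eps w\big)^{\frac1m}\le C(m)\,t^q\,P_\eps\big(w^{\frac1m}\big).
\]
Since $w_\eps\to t^qw$ uniformly, Fatou's lemma gives
\[
  \int_{\{t^qw>3\del\}}u(t)\le C(m)\,t^q\Big(\|\Delta w\|+\io w^{\frac1m}\Big).
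\]
As $w>0$ a.e., it suffices to let $\del\searrow0$ and to minimize over $w$.
\qed

In the opposite direction, a surviving singular part creates its own Carleson set, at least when the initial potential is continuous.

\begin{lem}\label{lemA}
Let $\mu\in\M$ be such that $G\mu\in C^0(\bom)$. Then for each $t>0$ the measure $\sig_t$ is carried by an $m$-Carleson set,
and $\sig_t=0$ for all large $t$.
\end{lem}
\proof
By (\ref{W}) we have $W_\eps(t)\ge a_\eps(t)-\max G\mu$. In view of (\ref{up}), $a(t)=\infty$ would imply $u_\eps(t)\to0$ uniformly, which
contradicts mass conservation. We are thus in case ii) of Lemma \ref{lemL}. Since $a_\eps(t)\ge ct$, the same inequalities show that for
large $t$ the functions $u_\eps(t)$ are uniformly bounded, so that $\sig_t=0$.

Now fix any $t>0$. The function
\[
  w:=a(t)+G\mu_t-G\mu
\]
is a lower semicontinuous representative of $W(t)$. It satisfies $P_sw\to w$ at every point as $s\searrow0$, and in particular $w\ge0$.
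We have $\Delta w=\mu-\sig_t-u(t)\ge-u(t)$, and for each $\del>0$, (\ref{up}) shows that $u(t)$ is essentially bounded on $\{w>\del\}$.
By Lemma \ref{lemK}, the limit $w_\del:=\lim_{s\searrow0}P_s(w-\del)_+$ exists everywhere and is finite and upper semicontinuous.
Since $w-\del\le w_\del\le w$ for all $\del>0$, it follows that $w$ is continuous. Moreover,
$\beta(w/t)\le\frac1t\int_0^tu(s)ds\in L^1(\Om)$ by Jensen's inequality. Hence $\{w=0\}$ is an $m$-Carleson set.

Suppose that $w(x)>0$. The kernel $G$ is lower semicontinuous, $u_\eps(t)\stackrel{\star}{\rightharpoonup}\mu_t$, and $P_\eps G\mu\to G\mu$ uniformly.
Thus (\ref{W}) gives
\[
  \liminf_{\eps\searrow0,\ y\to x}W_\eps(y,t)\ge w(x)>0 .
\]
By (\ref{up}), $u_\eps(t)$ is bounded near $x$ uniformly for small $\eps$, and so $\sig_t$ vanishes near $x$.
\qed

To treat general measures we use three classical facts from potential theory for $n\ge2$ (\cite{Lan}). Compact subsets of $\{U_0\mu=\infty\}$ have
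zero capacity. Each nonempty compact set of zero capacity carries a finite measure $\lam$ with $U_0\lam=\infty$ on this set (Evans' theorem).
Finally, by Lusin's theorem and the continuity principle, $\{U_0\mu<\infty\}$ contains compact sets $F$ of almost full $\mu$-measure
for which $U_0(\mu|_F)$ is finite and continuous.

\begin{lem}\label{lemP}
Let $\mu\in\M$ and $Z:=\{U_0\mu=\infty\}$. Then $\CC(E)=0$ for each compact $E\subset Z$, and for each $\eta>0$ there is a compact set
$F\subset\bom\setminus Z$ such that $\mu(\bom\setminus(Z\cup F))<\eta$ and $G(\mu|_F)\in C^0(\bom)$.
\end{lem}
\proof
Large constants show that $\CC(\emptyset)=0$. If $n=1$, then $Z=\emptyset$ and $G$ is continuous, so we may assume that $n\ge2$.

For nonempty $E$ let $\lam$ be given by Evans' theorem. By (\ref{G1}), $h:=G\lam$ is an integrable continuous map from $\bom$ to $(0,\infty]$
which is infinite on $E$. For $k\ge1$, the function $H(\xi):=k\,(1+k^{-2}\ln(1+\xi))^{-1}$ is convex on $[0,\infty)$ with $|H'|\le\frac1k$. Therefore
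$\Delta H(P_sh)\ge-\frac1k|P_s\Delta h|$, and since the left-hand side has mean value zero, its $L^1$ norm is at most $\frac2k\|\Delta h\|$.
Thus $w:=H(h)$ is continuous, vanishes on $E$, and satisfies $\|\Delta w\|\le\frac2k\|\Delta h\|$ and $\io w^{1/m}\le Ck^{1/m}$.
Letting $k\to\infty$ gives $\CC(E)=0$.

Next take $F$ such that $U_0(\mu|_F)$ is finite and continuous. By Dini's theorem, $\int_F(g(|x-y|)-k)_+d\mu(y)\to0$ uniformly in $x\in\bom$ as
$k\to\infty$. By (\ref{G1}), $G(\mu|_F)$ is then the uniform limit of the continuous functions $\int_F\min\{G(\cdot,y),k\}d\mu(y)$.
\qed

\proofof{Theorem \ref{theo5}}
The estimate (\ref{5.1}) is Lemma \ref{lemB}. It shows that $\sig_t\ne0$ for small $t$ if $\mu$ charges an $m$-Carleson set.

Take $Z$, $\eta$ and $F$ from Lemma \ref{lemP}, and let $\sig_t'$ belong to $\mu':=\mu|_F$. By (\ref{contr}),
\begin{equation}\label{5.2}
  \|\sig_t\|\le\|\sig_t'\|+\mu(Z)+\eta .
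\end{equation}
If $\mu$ vanishes on all $m$-Carleson sets, then $\mu(Z)=0$ by Lemma \ref{lemP}, and $\sig_t'=0$ by Lemma \ref{lemA}, because $\sig_t'\le\mu$.
As $\eta$ is arbitrary, $\sig_t=0$.

For general $\mu$, (\ref{5.1}) and Lemma \ref{lemP} give $\sig_t\ge\mu|_Z$. Since $\sig_t'=0$ for large $t$, (\ref{5.2}) shows that
$\|\sig_t-\mu|_Z\|\le\eta$ for all large $t$.
\qed

\proofof{Proposition \ref{prop6}}
Suppose that $\io\dist(x,E)^{-2q}dx<\infty$, so that in particular $|E|=0$. Let $\varrho$ be Whitney's regularized distance to $E$, which is
smooth off $E$, is comparable to $\dist(\cdot,E)$, and satisfies $|\nabla\varrho|+\varrho|D^2\varrho|\le C$. Put $w:=\varrho^{2-2q}$, and let $\chi$ be smooth
with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. In $\Om$, the derivatives of order at most two of $\chi(k\varrho)w$ are bounded by $C\varrho^{-2q}$,
uniformly in $k\ge1$. Hence $w\in W^{2,1}(\Om)$, and by the trace theorem $\Delta w$ is a finite measure on $\bom$. Since $w^{1/m}=\varrho^{-2q}$,
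the first claim in i) follows.

Now let $E$ be an $m$-Carleson set, with a corresponding function $w$; then $|E|=0$. If ii) failed, $E$ would carry a measure $\lam\in\M$ with
$\lam(B_r(x))\le r^d$ for all $x$ and all $r\le1$. For $d>0$ this is Frostman's lemma (\cite{Mat}), and for $d\le0$ a Dirac measure will do.
Differentiating with respect to the singular measure $\lam$, we find $x\in E$ such that
\[
  |\Delta w|(B_r(x))=O(r^d)\qquad\mbox{and}\qquad\int_{B_r(x)\cap\Om}w^{\frac1m}=o(r^d)\qquad\mbox{as }r\searrow0 .
\]
By the Gaussian upper bound in (\ref{gauss}) below, $P_s|\Delta w|(x)=O(s^{-q})$ and $P_s(w^{1/m})(x)=o(s^{-q})$ as $s\searrow0$. But then
$P_sw(x)=\int_0^sP_{s'}\Delta w(x)\,ds'\le Cs^{1-q}$, and Jensen's inequality leads to the contradiction
$P_s(w^{1/m})(x)\ge(P_sw(x))^{1/m}\ge cs^{-q}$.

Finally let $n=1$. By ii), $d=1-2q>0$. Let $I$ be a component of $\Om\setminus E$ with both endpoints in $E$, and let $M:=\sup_Iw$. Then
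\[
  |\Delta w|(I)+\int_Iw^{\frac1m}\ge\frac M{|I|}+|I|\,M^{\frac1m}\ge|I|^{d}\ge c\int_I\dist(x,E)^{-2q}dx,
\]
where the middle inequality follows by distinguishing whether or not $M\ge|I|^{2-2q}$. We sum over all such $I$. The at most two remaining
components contribute a finite amount because $2q<1$.
\qed

\section{Initial traces and uniqueness. Proof of Theorem \ref{theo8}}
We note first that for data $\mu=f\,dx$, alternative ii) in Proposition \ref{prop1} holds with $\sig_t=0$ and $u(t)=S(t)f$, since
$P_\eps f\to f$ in $L^1(\Om)$. This allows us to integrate an arbitrary mild solution down to $t=0$.

\begin{lem}\label{lemT}
Let $m\le0$, and let $\wh u$ be a mild solution. Then $\Phi(\wh u)\in L^1(\Om\times(0,T))$ for all $T>0$, and
$\wh u(t)\stackrel{\star}{\rightharpoonup}\mu$ as $t\searrow0$ for some $\mu\in\M$. The function $\wh W(t):=\int_0^t\Phi(\wh u(s))ds$ satisfies
$\Delta\wh W(t)=\mu-\wh u(t)$, and $b(t):={\rm ess\,sup}_\Om(\wh W(t))_+$ is finite and tends to $0$ as $t\searrow0$.
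\end{lem}
\proof
Applying the results of Section 2 to the datum $\wh u(s)$, we see that the mass of $\wh u$ is constant, that $\Phi(\wh u)\in L^1(\Om\times(s,t))$, and that
\begin{equation}\label{T1}
  \wh u(s)=\wh u(t)+\Delta\int_s^t\Phi(\wh u)\qquad\mbox{for }0<s<t .
\end{equation}
Moreover, $(t-s)^{-q}\wh u(t)$ is nonincreasing in $t>s$, and letting $s\searrow0$ shows that $\wh u$ satisfies (\ref{AB}). For a.e.~$T$ we have
$\Phi(\wh u(T))\in L^1(\Om)$, and then the bounds
\[
  -\wh u(s)\le\Phi(\wh u(s))\le\Phi\big((s/T)^q\,\wh u(T)\big),\qquad s\in(0,T),
\]
give integrability on $\Om\times(0,T)$, because $|m|q<1$. Since $\T$ is dense in $C^0(\bom)$, letting $s\searrow0$ in (\ref{T1}) yields the trace $\mu$ and the
identity for $\Delta\wh W$.

As in (\ref{up}), we have $\wh u(t)\le e\beta(q\wh W(t)/t)$. Since $\Delta\wh W(t)\ge-\wh u(t)$, Lemma \ref{lemK} shows that
\[
  b(t)\le\del+e\,\beta\Big(\frac{q\del}t\Big)+C\|\wh W(t)\|_{L^1(\Om)}\qquad\mbox{for all }\del>0 .
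\]
We let $t\searrow0$ and then $\del\searrow0$.
\qed

The uniform one-sided smallness of $\wh W$ is what permits comparison in both directions.

\medskip
\proofof{Theorem \ref{theo8}}
Let $\wh u$ be a mild solution, take $\mu$, $\wh W$ and $b$ from Lemma \ref{lemT}, and consider the evolution of $\mu$ constructed in Section 2.
Lemma \ref{lemC} gives $W_\eps\le P_\eps\wh W$. Hence case ii) of Lemma \ref{lemL} occurs, and $W\le\wh W$.

For the reverse inequality fix $s>0$, and let $\oW(t):=b(s)-\wh W(s)+W(t)$. Then $\oW(0)\ge0$, $\oW_t=\Phi(u)$, and
\[
  \Delta\oW(t)+u(t)=\wh u(s)-\sig_t\le\wh u(s).
\]
We apply Lemma \ref{lemC} with the datum $\wh u(s)$ and let $\eps\searrow0$. By Lemma \ref{lemL} this gives $\wh W(s+t)-\wh W(s)\le\oW(t)$, that is,
\[
  \wh W(s+t)\le W(t)+b(s).
\]
Letting $s\searrow0$ we conclude that $\wh W=W$. Therefore $\mu_t=\wh u(t)\,dx$ for all $t>0$. Thus $\wh u$ is determined by $\mu$, and $\sig_t=0$ for all $t>0$.

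Conversely, let $\mu\in\M$ be such that $\sig_t=0$ for all $t>0$. Then $\io u(t)=\|\mu\|=\io u_\eps(t)$, so that convergence in measure improves to
$u_\eps(t)\to u(t)$ in $L^1(\Om)$. Passing to the limit in $u_\eps(s+t)=S(t)u_\eps(s)$ shows that $u$ is a mild solution, and its trace is $\mu$ by (\ref{weak}).

The traces are therefore exactly the measures for which $\sig_t=0$ for all $t>0$, and these are identified by Theorems \ref{theo2} and \ref{theo5}.
\qed

\section{Appendix: The Neumann function. Proof of Lemma \ref{lemG}}
We use the classical bounds (\cite{EI}, \cite{CK})
\begin{equation}\label{gauss}
  p_s(x,y)\ge c\,s^{-\frac n2}e^{-\frac{|x-y|^2}{cs}}
  \qquad\mbox{and}\qquad
  p_s(x,y)+\sqrt s\,|\nabla_yp_s(x,y)|\le Cs^{-\frac n2}e^{-\frac{|x-y|^2}{Cs}},
\end{equation}
valid for $x,y\in\bom$ and $s\in(0,1]$. We also use that $p_s-\frac1{|\Om|}$ and its derivatives decay exponentially as $s\to\infty$.

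\medskip
\proofof{Lemma \ref{lemG}}
If $n=1$, then $G$ is Lipschitz continuous and $g$ is bounded, so there is nothing to prove. For $n\ge2$, integration of (\ref{gauss}) gives (\ref{G1}).

Let $x\in K\cup\pO$, and let $\Gamma_x$ be the standard fundamental solution of $-\Delta$ in $\R^n$ with pole at $x$. For $z\in\pO$ we have
$|\partial_\nu\Gamma_x(z)|\le C(K)|x-z|^{2-n}$; when $x\in\pO$ this is because $|(z-x)\cdot\nu(z)|\le C|z-x|^2$.
Green's formula in $\Om\setminus B_\rho(x)$ shows, as $\rho\searrow0$, that
\[
  -\Delta\Gamma_x=\frac1{\kappa(x)}\,\del_x+\partial_\nu\Gamma_x\,\HH^{n-1}|_{\pO}
\]
as functionals on $\T$. By (\ref{rep}) and (\ref{G1}), therefore,
\[
  \big|G(x,y)-\kappa(x)g(|x-y|)\big|\le C+C(K)\int_{\pO}\big(1+g(|y-z|)\big)|x-z|^{2-n}\,d\HH^{n-1}(z).
\]
For $n=2$ the integral is bounded. For $n\ge3$, the larger of $|x-z|$ and $|y-z|$ is at least $\frac12|x-y|$, so the integrand does not exceed
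\[
  C|x-y|^{\frac52-n}\Big(|x-z|^{\frac32-n}+|y-z|^{\frac32-n}\Big).
\]
The integral over $\pO$ of the expression in parentheses is bounded uniformly in $x$ and $y$, and (\ref{G2}) follows.
\qed

\end{document}
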